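\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\maxinv}{maxinv}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IF}{\mathbb F}

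\begin{document}

\title{Weighted blow-ups and desingularization of excellent surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We resolve subschemes of dimension at most two of an excellent regular scheme by weighted blow-ups, in any codimension and any characteristic, mixed characteristic included. Every point has a unique admissible center of maximal invariant, and the invariant drops when this center is blown up. The resulting algorithm is canonical and uses no history. This extends a theorem of Abramovich, Quek and Schober on plane curves over a field. The bound on the dimension is sharp: for threefolds, both the uniqueness and the drop fail in every positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about resolution of singularities by weighted blow-ups outside characteristic zero. In characteristic zero, Abramovich, Temkin and W{\l}odarczyk \cite{ATW}, and McQuillan with Marzo \cite{McQ}, resolve singularities by repeating one step: blow up the admissible center of maximal invariant. Abramovich, Quek and Schober \cite[Theorem~1.1]{AQS}, after their earlier paper \cite{AQS0}, proved that the same step resolves plane curves essentially of finite type over any field. They work with torus actions, so that the step can be iterated.

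For surfaces there is a known difficulty, found by W{\l}odarczyk \cite{Wl}. Over a perfect field of characteristic $2$, the umbrella $x^2+y^2z$ has invariant $(2,3,3)$ at all closed points of the $z$-axis, and $(2,2)$ at its generic point. The invariant is thus not upper semicontinuous, and the blow-up of $(x^2,y^3,z^3)$ reproduces the equation. Abramovich and Temkin \cite[Section~2.2]{AT} discuss this example and leave open how the algorithm should be adapted.

We show that for surfaces two rules suffice. The invariant is evaluated only at generic points of torus orbits. Moreover, a point is ignored if it lies on a singular curve whose own weighted blow-up already improves it. With these rules the method works for all excellent curves and surfaces, in any codimension.

All schemes are Noetherian. Let $T=\Gm^n$, $n\ge0$, act on an excellent regular scheme $W$, and let $Z\subset W$ be a nowhere dense $T$-stable closed subscheme. A point is \emph{invariant} if its closure is $T$-stable. We say that $[Z/T]$ has \emph{dimension at most two} if $\dim\cO_{Z,q}\le2$ for all invariant $q\in Z$. For schemes of finite type over a field and finite stabilizers, this holds when $\dim Z\le n+2$. Recall that $Z$ is \emph{quasi-regular} where $Z_{\rm red}$ is regular and $Z$ is normally flat along $Z_{\rm red}$. Let $\Sigma$ be the locus where this fails; for reduced $Z$ it is the singular locus.

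To an invariant point $q\in Z$ we attach a tuple
\[
\inv(q)=(H,-r,\delta_1,\delta_2),
\]
ordered lexicographically (Definition~\ref{Def:inv}). Here $H$ is a normalized Hilbert--Samuel series, $r$ is the codimension of the directrix, and the $1/\delta_i$ are the smallest admissible weights of the remaining parameters. For a hypersurface of order $\nu$, this is equivalent to the invariant $(a_1,a_2,\dots)=(\nu,\dots,\nu,\nu\delta_1,\nu\delta_2)$ of \cite{ATW,AQS}, with $\nu$ repeated $r$ times and infinite entries omitted. The invariant points of $\Sigma$ that the second rule retains are called \emph{essential} (Definition~\ref{Def:essential}). They are finite in number and include the generic points of $\Sigma$. Let $\maxinv(Z)$ be the largest value of $\inv$ at an essential point.

\begin{Thm}\label{Thm:main}
Let $Z\subset W$ and $T$ be as above, with $[Z/T]$ of dimension at most two and $\Sigma\neq\emptyset$.
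\begin{enumerate}
\item At each essential point $q$ there is a unique admissible center $J_q$ of maximal invariant. Those $J_q$ with $\inv(q)=\maxinv(Z)$ extend uniquely to a $T$-invariant center $\cJ$ on $W$, supported on the disjoint union of the closures of these points.
\item Let $W'=B_+$ be the cobordant blow-up of $\cJ$, with its action of $T'=T\times\Gm$, and let $Z'$ be the proper transform. Then $W'$ is excellent and regular, $[Z'/T']$ has dimension at most two, and $[W'/T']\to[W/T]$ is proper and an isomorphism away from $\Sigma$. If $T$ has finite stabilizers, then so does $T'$.
\item Either $Z'$ is quasi-regular, or $\maxinv(Z')<\maxinv(Z)$.
\end{enumerate}
After finitely many repetitions the proper transform is quasi-regular. The procedure commutes with surjective regular morphisms between such data that are equivariant for a surjection of tori.
\end{Thm}

The theorem of \cite{AQS} concerns hypersurfaces over a field with $[Z/T]$ of dimension one. Taking $T$ trivial, we obtain:

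\begin{Thm}\label{Thm:res}
Let $Z$ be a reduced, nowhere dense closed subscheme of dimension at most two of an excellent regular scheme $W$. There is a canonical finite sequence of weighted blow-ups, trivial away from the singular locus of $Z$, after which the proper transform of $Z$ is regular. All ambient stacks are regular with finite diagonalizable stabilizers, and each center depends only on the current proper transform and its embedding.
\end{Thm}

Theorem~\ref{Thm:main} is proved in Section~\ref{Sec:proofs}. It rests on a local statement.

\begin{Thm}\label{Thm:local}
Let $(\cO,\mm,K)$ be an excellent regular local ring, and $0\neq I\subset\mm$ an ideal with $\dim\cO/I\le2$.
\begin{enumerate}
\item There is a unique admissible center $J$ of maximal invariant. It has rational weights, and it is stable under flat local homomorphisms $\cO\to\cO'$ with $\mm\cO'=\mm'$ and separable residue extension.
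\item Let $Z'\subset B_+$ be the proper transform of $V(I)$ under the blow-up of $J$. At each $\Gm$-invariant point of $Z'$ above $\mm$, the triple $(H,-r,\delta_1)$ is strictly smaller than that of $I$.
\item If $\delta_2=\infty$, for instance if $\dim\cO/I=1$, then $H$ itself drops. This holds even for the restriction of $Z'$ to the exceptional divisor.
\end{enumerate}
\end{Thm}

One would like to remove the bound on the dimension. In Section~\ref{Sec:examples} we show that this is impossible.

\begin{Thm}\label{Thm:sharp}
For every prime $p$ there are isolated three-dimensional hypersurface singularities of the following two kinds.
\begin{enumerate}
\item Over $\IF_p$: one with two different admissible centers of maximal invariant.
\item Over $\IF_p(\lambda)$: one with a unique admissible center of maximal invariant, whose blow-up strictly increases the invariant at a $\Gm$-invariant point. It is the localization, at the generic point of an orbit, of a hypersurface over $\IF_p$ with a $\Gm$-action having finite stabilizers.
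\end{enumerate}
\end{Thm}

\begin{Rk}
That excellent surfaces can be resolved is not new. It is due to Lipman \cite{Li} and, in canonical and embedded form, to Cossart, Jannsen and Saito \cite{CJS}, following Hironaka. Strictly decreasing invariants for ordinary blow-ups were given by Cossart and Schober \cite{CS} and, for hypersurfaces, by Hauser and Perlega \cite{HP}. These depend on the exceptional divisors of earlier steps. What is new here is that the weighted method, without history, works for surfaces. We use none of these resolution theorems. Like \cite{AQS}, we do not make the exceptional divisor normal crossings. Theorem~\ref{Thm:sharp} concerns centers of maximal invariant and does not exclude other algorithms for threefolds.
\end{Rk}

\begin{Rk}
Several ideas are borrowed. Proving the drop on the weighted normal cone is W{\l}odarczyk's strategy \cite{Wl}, and localizing at the generic point of an orbit comes from \cite{AQS}. Our admissibility condition and Lemma~\ref{Lem:improve} are modeled on Hironaka's characteristic polyhedra and vertex preparation \cite{Hi67}. Weights are determined one at a time, as in \cite{McQ,Br}. Derivations of an imperfect residue field are a standard tool in the work of Cossart and Piltant \cite{CP}.
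\end{Rk}

\section{A review of Hilbert--Samuel series and the directrix}

Let $(\cO,\mm,K)$ be a regular local ring of dimension $d$, let $I$ be an ideal, and put $A=\cO/I$. Let $I^*\subset\gr_\mm\cO$ be the ideal of initial forms. Set
\[
H(I)=(1-t)^d\sum_{i\ge0}\dim_K(\gr^i_\mm A)\,t^i\in\IZ[t].
\]
We order these polynomials by the lowest coefficient in which they differ. A hypersurface of order $\nu$ has $H=1-t^\nu$, which increases with $\nu$. We write $H_q(Z)$ or $H_P(\fa)$ for the value at a point of a regular scheme, and $H(F)$ for the value of a homogeneous ideal $F$ at the origin. We use the following known facts.

\smallskip\noindent\textbf{(H1)} If $I\subset I_1$, then $H(I_1)\le H(I)$, with equality only if $I^*=I_1^*$. A flat local homomorphism with regular closed fiber preserves $H$.

\smallskip\noindent\textbf{(H2)} Let $\bar I$ be the image of $I$ modulo part of a regular system of parameters. Then $H(I)\le H(\bar I)$, and in case of equality $I^*$ maps onto $\bar I^*$. For one parameter $x$ this follows from the exact sequences $A/\mm^i\xrightarrow{x}A/\mm^{i+1}\to A/(x,\mm^{i+1})\to0$.

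\smallskip\noindent\textbf{(H3)} (Bennett, Hironaka, Singh; see \cite[Theorems~2.33, 3.2, 3.3]{CJS}.) On an excellent regular scheme, $q\mapsto H_q(Z)$ is upper semicontinuous with finitely many values. If $\fp\supset I$ and $\cO/\fp$ is regular, the following are equivalent: $H(I_\fp)=H(I)$; the ring $A$ is normally flat along $\fp$; the ideal $I^*$ is generated by the initial forms of elements $f_i\in I$ with $\ord_\fp f_i=\ord_\mm f_i$. The $\fp$-initial forms of such $f_i$ then generate $(I_\fp)^*$.

\smallskip\noindent\textbf{(H4)} For a homogeneous ideal $F\subsetneq K[X]$ there is a smallest space $\cT(F)$ of linear forms such that $F\cap K[\cT(F)]$ generates $F$. Its zero locus is the \emph{directrix}. The directrix has dimension at most $\dim K[X]/F$ and commutes with separable field extensions \cite[Chapter~2]{CJS}. If $\dim K[X]/F\le2$ and $P$ is a homogeneous prime with $H_P(F)=H(F)$, then $\cT(F)\subset P$. This is Hironaka's theorem on near points \cite{Hi70}, \cite[Theorem~3.14]{CJS}, applied to the blow-up of the vertex. Its hypothesis, that the characteristic be $0$ or at least $1+\frac12\dim$, is automatic here.

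\smallskip\noindent\textbf{(H5)} For bounded $d$ the values of $H$ are well-ordered, and the degrees of minimal generators of $I^*$ are at most a number $N(H)$. Indeed, one may pass to monomial initial ideals. By \cite{Ma} and the ascending chain condition, any infinite sequence of monomial ideals has members $M_i\supset M_j$ with $i<j$. So $H$ cannot decrease forever, and only finitely many monomial ideals have a given $H$.

\section{Weighted cones and their near points}\label{Sec:cones}

We first study the graded rings that will occur as weighted normal cones. Degrees are real numbers. \emph{Graded coordinates} of a positively graded polynomial ring are algebraically independent homogeneous generators, listed by decreasing degree.

\begin{Def}
Let $R=K[Y_1,\dots,Y_r,U_1,\dots,U_k]$ with $\deg Y_i=1$ and $\deg U_i=\omega_i$, where $1>\omega_1\ge\dots\ge\omega_k>0$. Put $S=K[U]$. Let $\fa\subsetneq R$ be homogeneous, and let $F\subset K[Y]$ be its restriction to $U=0$. We call $(R,\fa)$ a \emph{cone} if $R/\fa$ is free over $S$, the directrix of $F$ is zero, and $k+\dim K[Y]/F\le2$.

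A \emph{base of size $j\ge r$} is a subalgebra $\Lambda$, generated by the first $j$ members of a system of graded coordinates, such that $\fa\cap\Lambda$ generates $\fa$. Then $(\Lambda,\fa\cap\Lambda)$ is again a cone. A cone is \emph{trivial} if it has a base of size $r$.
\end{Def}

Fix monomials $Y^\beta$ forming a basis of $K[Y]/F$, and call them \emph{standard}. They form an $S$-basis of $R/\fa$. Consequently, homogeneous elements of $\fa$ generate $\fa$ as soon as their restrictions generate $F$. In $R/\fa$ we have $Y^\alpha=\sum c_{\alpha\beta}Y^\beta$, where $c_{\alpha\beta}\in S$ is homogeneous of degree $|\alpha|-|\beta|$, hence of order at least $|\alpha|-|\beta|$. So the image of $R_+^i$ is spanned by the $Y^\beta U^\gamma$ with $\beta$ standard and $|\beta|+|\gamma|\ge i$. With (H3), this gives
\begin{equation}\label{eq:vertex}
H_P(\fa)\le H_{R_+}(\fa)=H(F)
\end{equation}
for every homogeneous prime $P$. We call $P$ \emph{near} if equality holds and $P\ne R_+$.

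\begin{Lem}\label{Lem:near}
Let $P$ be near, and let $L$ be the residue field of $P\cap S$.
\begin{enumerate}
\item We have $k\ge1$. There is $c\in L^r$ such that $PL[Y]=(Y-c)$ and $\fa L[Y]$ is the translate $F(Y-c)L[Y]$.
\item If $P\cap S=0$ or $k=1$, the cone is trivial.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By (H4), $k\ge1$. The ideal $F_L=FL[Y]$ has zero directrix: for $k=1$ the field $L$ is $K$ or $K(U)$, and for $k=2$ we have $\dim K[Y]/F=0$. Let $\fb$ and $Q$ be the homogenizations of $\fa L[Y]$ and $PL[Y]$ in $L[Y_0,Y]$, and let $\fb_0$ be the restriction of $\fb$ to $Y_0=0$. For a homogeneous $G\in\fa$, the form $G(Y,0)$ is either zero or the part of $G$ of highest degree in $Y$. Hence $F_L\subset\fb_0$. As $Y_0$ is a nonzerodivisor modulo $\fb$, (H1)--(H3) give
\[
H(F)=H_P(\fa)\le H_Q(\fb)\le H(\fb)=H(\fb_0)\le H(F).
\]
Thus $\fb_0=F_L$ and $\dim L[Y_0,Y]/\fb\le2$. By (H4), $\cT(\fb)\subset Q$, so $Y_0\notin\cT(\fb)$. Modulo $Y_0$, the space $\cT(\fb)$ contains $\cT(F_L)$, which consists of all linear forms. So $\cT(\fb)$ has a basis $Y_i-c_iY_0$, and $\fb$ is generated by $F(Y-cY_0)$. This proves (1).

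(2) If $k=1$ and $U\in P$, then $P$ is a homogeneous maximal ideal by (1), which is excluded. So assume $P\cap S=0$. Since $P$ is homogeneous, each $c_i\in K(U)$ is a homogeneous fraction of degree $1$. It lies in $S$: for $k=1$ it is a monomial, and for $k=2$ it is integral over $S$. Since $R/\fa$ has no $S$-torsion, $F(Y-c)\subset\fa$. Hence $K[Y-c]$ is a base.
\end{proof}

The next statement provides a weighted directrix.

\begin{Prop}\label{Prop:base}
A cone has only one base of smallest size. This size does not change under separable extensions of $K$.
\end{Prop}

\begin{proof}
Uniqueness is clear if the smallest size is $r+k$. Two bases of size $r<r+k$ can be written $K[Y]$ and $K[Y-c]$ with $c\in S^r$. Then $F(Y)R=\fa=F(Y-c)R$. Over the infinite field $L=K(U)$, the homogeneous ideal $F_L$ is invariant under translation by $c$, hence by all multiples of $c$. So $c$ lies in the directrix of $F_L$, and $c=0$.

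In the remaining case $k=2$ and the smallest size is $r+1$. Let $\Lambda=K[Y,U_1]$ and $\Lambda'=K[Y-c,U_1']$ be bases. By \eqref{eq:vertex} for $\Lambda'$, the prime $P'=\Lambda'_+R$ is near. The cone $(\Lambda,\fa\cap\Lambda)$ is not trivial, so it has no near primes by Lemma~\ref{Lem:near}. By (H1), $P'\cap\Lambda=\Lambda_+$. Thus $U_1\in P'\cap S=(U_1')$, and we may take $U_1'=U_1$. Let $\xi$ be a zero of $\fa$ in $\overline{K(U)}{}^{\,r}$. Modulo $\fa$, both $\Lambda$ and $\Lambda'$ are finite over $K[U_1]$. So $\xi$ and $\xi-c$ are algebraic over $K(U_1)$. Hence $c\in K[U_1]^r$ and $\Lambda=\Lambda'$.

Suppose there is a base of size $j$ over a separable extension $K'$. We may assume that $K'$ is the function field of a smooth $K$-variety. Spread the base out and specialize at a closed point with separable residue field. This gives a base of size $j$ over $K^{\rm sep}$. The smallest base over $K^{\rm sep}$ is unique, so it descends to a graded subalgebra $\Lambda\subset R$. Homogeneous lifts of a basis of $\Lambda_+/\Lambda_+^2$ generate $\Lambda$ and extend to graded coordinates. By faithful flatness, $\Lambda$ is a base, of size at most $j$.
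\end{proof}

The following lemma replaces maximal contact. It says that a change of variable which works at the generic point of an orbit may be taken homogeneous and polynomial.

Let $k=2$, and let $g\in S$ be homogeneous and irreducible. Unless $g$ is a scalar multiple of $U_2$, it contains a pure power of $U_1$. So in suitable graded coordinates one of the following holds:
\begin{equation}\label{eq:cases}
\text{(i) } \deg g\ge2\omega_1;\qquad \text{(ii) } g=U_1;\qquad \text{(iii) } g=U_2 \text{ and } \omega_2<\omega_1 .
\end{equation}

\begin{Lem}\label{Lem:key}
Put $\delta=1/\omega_1$ and $D=S_{(g)}$. Let $\chi\in S[X]$ be monic and homogeneous of degree $\mu\ge1$, where $\deg X=1$. Suppose that for some $\varphi\in D$,
\[
\chi=\sum_{i=0}^\mu c_i\,(X-\varphi)^{\mu-i}\qquad\text{with }\ord_g c_i\ge i\delta .
\]
Then there is $\psi\in S$, zero or homogeneous of degree $1$, with $\ord_g(\varphi-\psi)\ge\delta$.
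\end{Lem}

\begin{proof}
In cases (ii) and (iii), write $S=K[g,V]$. Suppose $j=\ord_g\varphi<\delta$, and let $a(V)g^j$ be the leading term of $\varphi$ in $K(V)[[g]]$. The leading term of the homogeneous polynomial $\chi(0)$ is then $(-ag^j)^\mu$. So $ag^j$ is a monomial of $S$ of degree $1$. Replacing $X$ by $X-ag^j$ and $\varphi$ by $\varphi-ag^j$ increases $j$. We conclude by repeating this.

In case (i), let $v$ be the valuation on $D[X]$ with $v\big(\sum b_i(X-\varphi)^i\big)=\min_i(i+\omega_1\ord_g b_i)$. Let $\cA$ be the set of homogeneous $G\in S[X]$ with $v(G)\ge\deg G$. It contains $\chi$ and is stable under the Hasse derivatives $\partial_X^{(i)}$. A nonzero homogeneous $c\in S$ has $v(c)\le\frac12\deg c$, so $\cA\cap S=K$. The leading coefficient in $X$ of a polynomial is one of its Hasse derivatives. Hence each nonzero element of $\cA$ is monic up to a scalar.

Take a monic $G\in\cA$ of smallest positive degree $m$. Then $\partial_X^{(i)}G=0$ for $0<i<m$. Therefore
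\[
G=X^m+c=(X-\varphi)^m+(\varphi^m+c),\qquad c\in S,\quad \ord_g(\varphi^m+c)\ge m\delta .
\]
If $m=1$, take $\psi=-c$. Suppose $m\ge2$. Since $\partial_XG=0$, the field $K$ has positive characteristic $p$ dividing $m$. If $c$ were a $p$-th power in $S$, then $G^{1/p}\in\cA$, against minimality. So $\theta c\ne0$ for a derivation $\theta$ which is either some $\partial/\partial U_i$ or a derivation of $K$ acting on coefficients. It extends to $D$ and kills $\varphi^m$, so $\ord_g\theta c\ge m\delta-1$. As $\theta c$ is homogeneous of degree at most $m$, we get
\[
m\ \ge\ \deg\theta c\ \ge\ 2\omega_1(m\delta-1)\ =\ 2m-2\omega_1\ >\ 2m-2\ \ge\ m ,
\]
a contradiction.
\end{proof}

\section{Admissible centers and the invariant}\label{Sec:inv}

Let $x=(x_1,\dots,x_d)$ be a regular system of parameters of $\cO$, and let $1\ge w_1\ge\dots\ge w_d\ge0$ be real numbers. The \emph{center} $J$ with \emph{coordinates} $x$ and \emph{weights} $w$ is the filtration by the ideals $J_c=(x^\alpha: w\cdot\alpha\ge c)$. Its \emph{support} is cut out by $\fp=J_{>0}$. The graded ring $\gr_J\cO$ is the polynomial ring over $\cO/\fp$ in the initial forms of the $x_i$ with $w_i>0$; see \cite{Hi67,QR}. In particular $J_c$ is $\fp$-primary for $c>0$, and $J$ defines a valuation $v_J$. Every $f$ is a finite sum of distinct monomials with unit coefficients, and $v_J(f)$ is the least weight of these monomials.

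We call $J$ \emph{punctual} if $w_d>0$. For $0<t\le1$, the \emph{truncation} $J(t)$ has the same coordinates and the weights $\max(w_i,t)$. For $t$ below all positive weights,
\begin{equation}\label{eq:trunc}
J_c\subset J(t)_c\subset J_c+\mm^{\lceil\gamma/t\rceil},
\end{equation}
where $\gamma>0$ depends only on $w$ and $c$. Hence $J_c=\bigcap_tJ(t)_c$.

\begin{Lem}\label{Lem:coord}\
\begin{enumerate}
\item A regular system of parameters $x'$ with $v_J(x_i')\ge w_i$ for all $i$ is a system of coordinates for $J$.
\item Let $\cO\to\cO'$ be a flat local homomorphism of regular local rings. A filtration $J$ of $\cO$ whose extension to $\cO'$ is a center is itself a center.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The ideals defined by $x'$ are contained in the $J_c$. In the punctual case they have the same colength. The general case follows by truncating.

(2) Let $\fp=J_{>0}$. By flat descent, $\cO/\fp$ is regular and $(\gr_J\cO)_+/(\gr_J\cO)_+^2$ is free over it, of rank the height of $\fp$. Lift a homogeneous basis to $x_1,\dots,x_j\in\cO$. Their monomials of weight at least $c$ generate $J_c\cO'$ modulo every $J_{c'}\cO'$. So they generate $J_c\cO'$ by Nakayama's lemma, and $J_c$ by faithful flatness. In particular the $x_i$ generate $\fp$, and are part of a regular system of parameters.
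\end{proof}

\begin{Def}
A center $J$ is \emph{admissible} for $I$ if $I^*$ is generated by the images of the maps $I\cap J_\nu\to\mm^\nu/\mm^{\nu+1}$, for integers $\nu\ge1$. Elements $f_i\in I\cap J_{\nu_i}$ of order $\nu_i$ whose initial forms minimally generate $I^*$ are called \emph{witnesses}. An admissible center has \emph{maximal invariant} if its weight vector is lexicographically smallest among admissible centers.
\end{Def}

For $I=(f)$ of order $\nu$, admissibility means $v_J(f)\ge\nu$. In the notation of \cite{ATW,AQS}, $J$ is then the admissible center $(x_1^{a_1},\dots,x_d^{a_d})$ with $a_i=\nu/w_i$. Truncations of admissible centers are admissible.

From now until the end of Section~\ref{Sec:exist}, assume $0\ne I\subset\mm$ and $\dim A\le2$. Put $r=\dim\cT(I^*)$ and $e=d-r\le\dim A$. The initial forms of witnesses involve only variables of weight $1$, so an admissible center has at least $r$ such variables. Conversely, if $y_1,\dots,y_r$ lift a basis of $\cT(I^*)$, then weight $1$ on $y$ and $1-\epsilon$ on the other parameters is admissible for small $\epsilon$. We therefore look at admissible centers with exactly $r$ weights equal to $1$, and write their coordinates as $(y,u)$.

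\begin{Lem}\label{Lem:cone}
Let $J$ be such a center, and assume it is punctual. Then $(R,\fa)=(\gr_J\cO,\ini_JI)$ is a cone with $k=e$ and $F=I^*\cap K[Y]$. In particular, the $y^\beta u^\gamma$ with $\beta$ standard give a $K$-basis of $\gr_JA=R/\fa$.
\end{Lem}

\begin{proof}
Put $F=I^*\cap K[Y]$, and call $y^\beta u^\gamma$ standard if $\beta$ is standard for $F$. These monomials give a basis of $\gr_\mm A$. It suffices to show that they give a basis of $R/\fa$. For witnesses $f_i$ with initial forms $F_i(Y)$ we have $\ini_Jf_i\equiv F_i\bmod(U)$, so they span.

Suppose that $f\in I+J_{>c}$ is a nonempty sum of standard monomials of weight $c$ with unit coefficients. Let $m$ be the least ordinary degree of these monomials. Let $M_i$ be generated by the monomials of weight $>c$ and degree $\ge i$. Each witness $f_l$ differs from a lift of $F_l(Y)$ by a combination of monomials of weight $\ge\nu_l$ and degree $>\nu_l$. Hence every element of $M_i$ is congruent modulo $I+M_{i+1}$ to a sum, with unit coefficients, of standard monomials of degree $i$ and weight $>c$. Apply this to $f\in I+M_i$ for $i=0,1,\dots$. For $i<m$ the sum must be empty, so $f\in I+M_{i+1}$. For $i=m$ we obtain two different expansions of the class of $f$ in $\gr_\mm^mA$, which is absurd.
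\end{proof}

\begin{Lem}\label{Lem:improve}
Let $J$, with weights $w$, be as in Lemma~\ref{Lem:cone}.
\begin{enumerate}
\item If the cone has a base of size $j<d$, there is an admissible center with weights $(w_1,\dots,w_j,(1-\epsilon)w_{j+1},\dots,(1-\epsilon)w_d)$ for some $\epsilon>0$.
\item Suppose $e=2$ and $w_{r+2}<w_{r+1}$. If in some graded coordinates $\fa$ has homogeneous generators in $K[Y]+U_2R$, there is an admissible center whose last two weights are both less than $w_{r+1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Lift the graded coordinates to $\cO$. The lifts generate $\mm$, so they are coordinates of $J$. In (1), take homogeneous generators of $\fa$ lying in the base. In both cases, keep only generators $G_i$ whose restrictions $G_i(Y,0)$ minimally generate $F$. Put $\nu_i=\deg G_i$, and choose $f_i\in I$ with $\ini_Jf_i=G_i$. Set $w'=(w_1,\dots,w_j,0,\dots,0)$ in (1), and $w'=(1,\dots,1,0,\max\nu_i)$ in (2). The monomials of $G_i$ have $w'$-weight at least $\nu_i$. The finitely many other monomials of $f_i$ have $w$-weight greater than $\nu_i$. So the $f_i$ are witnesses for the weights $(1-\epsilon)w+\epsilon w'$ if $\epsilon$ is small.
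\end{proof}

\begin{Def}\label{Def:inv}
If $e\ge1$, let $\omega_1$ be the infimum of $w_{r+1}$ over all admissible centers. If $e=2$ and $\omega_1>0$, let $\omega_2$ be the infimum of $w_{r+2}$ over those with $w_{r+1}=\omega_1$. In all other cases put $\omega_i=0$. Let $w^*=(1,\dots,1,\omega_1,\dots,\omega_e)$, with $r$ ones, and $\delta_i=1/\omega_i\in(1,\infty]$. The \emph{invariant} is $\inv(I)=(H(I),-r,\delta_1,\delta_2)$.
\end{Def}

These infima are attained when they are positive. To see this, fix coordinates and witnesses, and put $N=N(H)$. The least $t$ for which they are witnesses for $(1,\dots,1,t,\dots,t)$ is $0$ or $a/b$, with positive integers $a\le N$ and $b$. For $(1,\dots,1,\omega_1,t)$ it is $0$ or $(a-a'\omega_1)/b$, with an integer $a'$ satisfying $0\le a'\omega_1<a\le N$. In each case there are finitely many numerators, so the values accumulate only at $0$. This also shows that $w^*$ is rational. With (H5), it shows that \emph{for bounded $d$ the values of $\inv$ are well-ordered}.

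An admissible center with weights $w^*$ has maximal invariant. It exists if all $w_i^*>0$; the other case is treated in Section~\ref{Sec:exist}. Call a homomorphism $\cO\to\cO'$ \emph{separable} if it is as in Theorem~\ref{Thm:local}(1).

\begin{Prop}\label{Prop:unique}\
\begin{enumerate}
\item Let $r\le j<d$ and $0<t\le w_j^*$. At most one admissible center has weights $(w_1^*,\dots,w_j^*,t,\dots,t)$.
\item At most one admissible center has weights $w^*$.
\item Separable homomorphisms preserve $\inv$, and preserve the center in (2).
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $J,J'$ be two such centers, with coordinates $x,x'$. Their truncations at $w_j^*$ agree. For $j=r$ both are $\mm$-adic, and for $j=r+1$ this is the case $j=r$. By Lemma~\ref{Lem:coord}, for $s\in[t,w_j^*]$ we have $J(s)=J'(s)$ if and only if $v_{J(s)}(x_i')\ge w_i^*$ for $i\le j$. This is a closed condition. Let $s$ be the least solution, and suppose $s>t$.

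We claim that $K[X_1,\dots,X_j]=K[X_1',\dots,X_j']$ in $\gr_{J(s)}\cO$. If $s=1$, both equal $K[\cT(I^*)]$. Let $s<1$. Since $s>t$, the $J(s)$-initial forms of witnesses for $J$ lie in $K[X_1,\dots,X_j]$, and similarly for $J'$. So both algebras are bases. They have the smallest size, since for $j=r+1$ a base of size $r$ would lower $\omega_1$ by Lemma~\ref{Lem:improve}. Proposition~\ref{Prop:base} proves the claim.

Thus, for $i\le j$, the element $x_i'$ is a combination of monomials of weight $w_i^*$ in $x_1,\dots,x_j$ and of monomials of larger $J(s)$-weight. So $s-\epsilon$ is also a solution, a contradiction.

(2) This is clear for $e=0$. Otherwise apply (1) to all small truncations.

(3) The tangent cone commutes with the extension, so $H$ and $r$ are preserved by (H4). Admissible centers extend, so $w^*$ can only decrease. Suppose it first decreases at index $j+1$, and put $t=w^*_{j+1}>0$. Let $J$ be admissible on $\cO$ with weights $(w_1^*,\dots,w_j^*,t,\dots,t)$. Let $J'$ be admissible on $\cO'$ with $t$ replaced by a smaller positive number. By (1), $J\cO'=J'(t)$. So the cone of $J$ acquires a base of size $j$ over the residue field of $\cO'$. By Proposition~\ref{Prop:base} it has one over $K$, and Lemma~\ref{Lem:improve} contradicts the definition of $w^*$. The last assertion follows from (2).
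\end{proof}

\section{Weighted blow-ups and the drop of the invariant}\label{Sec:blowup}

We recall the construction from \cite{Wl,QR}; see also \cite[Sections~4 and~5]{AQS}. A \emph{center} $\cJ$ on a regular scheme $W$ is a filtration by ideals which is trivial off a regular closed subscheme, its support, and is given near the support by weighted monomials in local equations $x_1,\dots,x_j$ as above. Assume that the weights are rational, with least common denominator $\ell$. Put
\[
B=\Spec_W\bigoplus_{i\in\IZ}\cJ_{i/\ell}\,s^{-i},\qquad\text{locally}\quad \Spec\cO_W[s,x_1',\dots,x_j']/(x_i-s^{\ell w_i}x_i').
\]
The \emph{cobordant blow-up} is $B_+=B\smallsetminus V(x_1',\dots,x_j')$, and $E=V(s)\subset B_+$ is the exceptional divisor. Both are regular, and $E$ is $\Spec\gr_\cJ\cO_W$ minus the vertex. Set-theoretically $E$ is the preimage of the support, and $B_+\smallsetminus E$ is the product of $\Gm$ with the complement of the support. The group $\Gm$ acts on $B_+$ with finite stabilizers. The \emph{weighted blow-up} $[B_+/\Gm]\to W$ is proper, so $\Gm$-stable closed subsets of $B_+$ have closed image.

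The \emph{proper transform} $Z'$ of $Z=V(I)$ is defined by $\bigoplus(I\cap\cJ_{i/\ell})s^{-i}$. Hence $Z'\cap E$ is defined in $E$ by $\ini_\cJ I$. We compute $H(Z'\cap E)$ inside $E$, so that $H(Z')\le H(Z'\cap E)$ on $E$ by (H2).

In this section $\cO$ is excellent, $W=\Spec\cO$, and $J$ is an admissible center with weights $w^*$. Let $j$ be the number of positive weights.

\begin{Prop}\label{Prop:drop1}
If $\omega_2=0$, then $H(Z'\cap E)<H(I)$ at all points of $E$, and $H(Z')<H(I)$ at all points of $B_+$.
\end{Prop}

\begin{proof}
The loci where these inequalities fail are closed and $\Gm$-stable. By properness, it is enough to prove the first one at $\Gm$-invariant points over $\mm$. These are the homogeneous primes $P\neq\Lambda_+$ of $\Lambda=K[X_1,\dots,X_j]$. Here $\Spec\Lambda$ is cut out in $\Spec\gr_J\cO$ by the parameters $x_{j+1},\dots,x_d$.

For small $t$, the $J(t)$-initial forms $G_i$ of witnesses $f_i$ lie in $\Lambda$, and they are the images there of the $\ini_Jf_i$. So $\Lambda$ is a base of the cone of $J(t)$, and $(\Lambda,(G_i))$ is a cone with $k=j-r\le1$. If $k=1$ it is not trivial, by Lemma~\ref{Lem:improve}. By Lemma~\ref{Lem:near} it has no near primes. Now (H1) and (H2) give $H_P(Z'\cap E)\le H_P((G_i))<H(I)$.
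\end{proof}

\begin{Prop}\label{Prop:drop2}
If $\omega_2>0$, then $(H,-r,\delta_1)$ is smaller than for $I$ at every $\Gm$-invariant point $q'\in Z'$ over $\mm$.
\end{Prop}

\begin{proof}
Let $(R,\fa)$ be the cone of $J$. It has $k=2$, and by Lemma~\ref{Lem:improve} its only base is $R$. The point $q'$ is a homogeneous prime $P\ne R_+$ containing $\fa$, so $\dim\cO_{Z',q'}\le2$. Let $I'$ be the ideal of $Z'$ at $q'$, with invariant $(H',-r',\delta_1',\delta_2')$. Suppose that the triple does not drop. By \eqref{eq:vertex}, $H'\le H_P(\fa)\le H(F)=H(I)$, so these are equalities and $P$ is near.

Since $R/\fa$ is finite over $S$, we have $P\cap S\ne S_+$. By Lemma~\ref{Lem:near}, $P\cap S\neq0$. So $P\cap S=(g)$ with $g$ homogeneous and irreducible. Put $D=S_{(g)}$, $L=D/(g)$ and $\delta=\delta_1$. By the same lemma, $P$ has residue field $L$, and modulo $(s,g)$ the ideal $I'$ becomes $F(Y-c)$.

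\smallskip\emph{Step 1: a center on the cone.}
By the equality case of (H2), $I'^*$ maps onto $(\fa R_P)^*$ modulo $s$, and onto $F_L$ modulo $(s,g)$. As $F_L$ has zero directrix, $\cT(I'^*)$ maps onto the span of $Y-c$. Thus $r'\ge r$. By our assumption, $r'=r$ and $\delta_1'\ge\delta$. So $I'$ has an admissible center with weights $(1,\dots,1,\omega_1,\omega_1)$. Its coordinates $y'$ of weight $1$ lift a basis of $\cT(I'^*)$. Hence $(y',s,g)$ is a regular system of parameters, and a system of coordinates by Lemma~\ref{Lem:coord}. Reducing witnesses modulo $s$, we see that the center $J'$ on $R_P$ with coordinates $(y',g)$ and weights $(1,\dots,1,\omega_1)$ is admissible for $\fa R_P$.

The discrete valuation rings $D$ and $R_P/(y')$ have the same uniformizer and residue field. So there are $\varphi_i\in D$ with $Y_i-\varphi_i\in(y',g^{\lceil\delta\rceil})$. Then $(Y-\varphi,g)$ are coordinates of $J'$. The ideal $(\fa R_P)^*$ is generated by forms in $Y-\varphi$ and reduces to $F_L$ modulo $g$, so it is generated by $F(Y-\varphi)$. The elements $(Y-\varphi)^\beta$, with $\beta$ standard, form a $D$-basis of $(R/\fa)\otimes_SD$. Lemma~\ref{Lem:cone}, applied to $J'$, shows that in this ring
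\begin{equation}\label{eq:orders}
(Y-\varphi)^\alpha=\sum_\beta b_{\alpha\beta}(Y-\varphi)^\beta\qquad\text{with }\ord_g b_{\alpha\beta}\ge\delta\,(|\alpha|-|\beta|).
\end{equation}

\smallskip\emph{Step 2: making the center homogeneous.}
Let $\chi_i\in S[X]$ be the characteristic polynomial of $Y_i$ on the free $S$-module $R/\fa$. It is monic and homogeneous. By \eqref{eq:orders}, each principal $m\times m$ minor of the matrix of $Y_i-\varphi_i$ has order at least $m\delta$. So Lemma~\ref{Lem:key} applies to $\chi_i$ and $\varphi_i$, and yields $\psi_i\in S$. Then $(Y-\psi,g)$ are also coordinates of $J'$. After the graded change of coordinates $Y\mapsto Y-\psi$, we may therefore assume that \eqref{eq:orders} holds with $\varphi=0$.

\smallskip\emph{Step 3: the contradiction.}
Let $F_i$ be homogeneous generators of $F$. Then $\fa$ is generated by homogeneous elements $F_i(Y)-\sum_\beta c_{i\beta}Y^\beta$, with $\beta$ standard and $c_{i\beta}\in S_+$. By \eqref{eq:orders},
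\[
\omega_1\ord_g c_{i\beta}\ge\deg c_{i\beta}.
\]
Consider the cases of \eqref{eq:cases}. In case (i), all $c_{i\beta}$ vanish and $K[Y]$ is a base. In case (ii), all $c_{i\beta}$ lie in $K[U_1]$ and $K[Y,U_1]$ is a base. In case (iii), $U_2$ divides all $c_{i\beta}$. In each case Lemma~\ref{Lem:improve} contradicts the definition of $w^*$.
\end{proof}

\begin{Lem}\label{Lem:support}
Suppose that $J$ is not punctual, and let $\fp=J_{>0}$. Then $A$ is normally flat along $\fp$, and $V(\fp)$ is exactly the locus in $\Spec\cO$ where $H=H(I)$. Moreover $\inv(I_\fp)=\inv(I)$, and $J\cO_\fp$ is the admissible center of maximal invariant for $I_\fp$.
\end{Lem}

\begin{proof}
Witnesses satisfy $\ord_\fp f_i\ge v_J(f_i)=\ord_\mm f_i$. By (H3), $A$ is normally flat along $\fp$, the function $H$ is constant on $V(\fp)$, and $J\cO_\fp$ is admissible. Off $V(\fp)$, Proposition~\ref{Prop:drop1} gives $H<H(I)$.

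By the same proposition, $H(\ini_{J\cO_\fp}I_\fp)<H(I)$ away from the vertex. If $j=r$, this forces the directrix of $I_\fp$ to be zero, and we are done. If $j=r+1$, then $\dim\cT(I_\fp^*)=r$, because $\dim A_\fp\le1$. If a weight below $\omega_1$ were admissible at $\fp$, then $J\cO_\fp$ would be a truncation of that center, by Proposition~\ref{Prop:unique}(1). Its cone would be trivial and would have the near prime $(Y)$, which is impossible.
\end{proof}

\section{Proofs}\label{Sec:proofs}

\subsection{The local theorem}\label{Sec:exist}

\begin{proof}[Proof of Theorem~\ref{Thm:local}]
By Propositions~\ref{Prop:unique}, \ref{Prop:drop1} and~\ref{Prop:drop2}, it remains to construct an admissible center with weights $w^*$ when $w_j^*>0=w^*_{j+1}$ for some $j<d$.

For each small $t>0$ there is a unique admissible center $J^t$ with weights $(w_1^*,\dots,w_j^*,t,\dots,t)$, and $J^{t'}(t)=J^t$ for $t'<t$. By \eqref{eq:trunc}, for $i\le j$ we have
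\[
J^t_{w_i^*}\subset J^{t'}_{w_i^*}+\mm^{\lceil\gamma/t\rceil},
\]
with $\gamma>0$ independent of $t$ and $t'$. By Lemma~\ref{Lem:coord}, coordinates of $J^t$ can thus be turned into coordinates of $J^{t'}$ by adding elements of $\mm^{\lceil\gamma/t\rceil}$. Along a sequence $t\to0$ they converge in $\widehat\cO$. The limit defines a center $\widehat J$ with weights $w^*$ and truncations $J^t\widehat\cO$. Put $\widehat I=I\widehat\cO$. For each $\nu$ and $a\gg0$, the Artin--Rees lemma gives
\[
\widehat I\cap(\widehat J_\nu+\widehat\mm^a)\subset(\widehat I\cap\widehat J_\nu)+\widehat\mm^{\nu+1}.
\]
So for small $t$, witnesses for $J^t$ can be changed into witnesses for $\widehat J$. Thus $\widehat J$ is admissible.

Let $\widehat\fp=\widehat J_{>0}$, and let $\fp\subset\cO$ be the radical ideal of the closed set $\{H=H(I)\}$. Since $\cO\to\widehat\cO$ is regular, (H1) and Lemma~\ref{Lem:support} give $\fp\widehat\cO=\widehat\fp$. So $\fp$ is prime, and $\cO_\fp\to\widehat\cO_{\widehat\fp}$ is separable. By Lemma~\ref{Lem:support} and Proposition~\ref{Prop:unique}, $I_\fp$ has a punctual center $J^0$ of maximal invariant, which extends to $\widehat J\widehat\cO_{\widehat\fp}$. Put $J_c=J^0_c\cap\cO$. For $c>0$, both $J_c\widehat\cO$ and $\widehat J_c$ are $\widehat\fp$-primary, and they agree at $\widehat\fp$. So they are equal. By Lemma~\ref{Lem:coord}(2), $J$ is a center. It is admissible because $(I\cap J_\nu)\widehat\cO=\widehat I\cap\widehat J_\nu$.
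\end{proof}

\subsection{From local centers to a global one}

Let $Z\subset W$ and $T$ be as in Theorem~\ref{Thm:main}. The generic points of a $T$-stable closed set are invariant. By (H1) and (H3), $\Sigma$ is closed, nowhere dense in $Z$, and compatible with regular morphisms; in particular it is $T$-stable. So an invariant point $q\in\Sigma$ has \emph{height} $\dim\cO_{Z,q}$ equal to $1$ or $2$. Those of height $1$ are generic points of $\Sigma$. One of height $2$ is the only invariant point in its closure.

Let $J_q$ be the center of Theorem~\ref{Thm:local} on $\cO_{W,q}$. Its support is not a component of $Z$. Otherwise normal flatness would make its ideal nilpotent in $\cO_{Z,q}$, and $q\notin\Sigma$. In particular $J_q$ is punctual if $q$ has height $1$.

If $J_q$ is punctual, let $\cJ^q_c\subset\cO_W$ be the ideal of functions whose germ at $q$ lies in $(J_q)_c$. The only associated point of $\cO_W/\cJ^q_c$ is $q$. Let $\pi\colon W_1\to W$ be a regular morphism. The associated points of the pullback are the generic points $q_1$ of $\pi^{-1}(q)$, and each $\cO_{W,q}\to\cO_{W_1,q_1}$ is separable. Hence
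\begin{equation}\label{eq:pullback}
\cJ^q\cO_{W_1}=\bigcap_{q_1}\cJ^{q_1}.
\end{equation}
Applied to the action and the projection $T\times W\to W$, this shows that $\cJ^q$ is $T$-invariant. If a stalk of $\cJ^q$ is a center, then $\cJ^q$ is a center nearby: the coordinates spread out, and primary ideals are determined at $q$. The open set where $\cJ^q$ is a center contains $q$, and it is $T$-stable by Lemma~\ref{Lem:coord}(2). If $q$ has height $2$, this set is therefore all of $W$.

\begin{Lem}\label{Lem:dim}
Let $\cJ$ be a $T$-invariant center supported in $\Sigma$. Then the assertions of Theorem~\ref{Thm:main}(2) hold. If $q'\in W'$ is invariant with image $q$, then $\dim\cO_{W',q'}\le\dim\cO_{W,q}$.
\end{Lem}

\begin{proof}
The action of $T$ lifts to the Rees algebra and commutes with $\Gm$. So everything except the dimensions follows from the recollections in Section~\ref{Sec:blowup}. The point $q$ is invariant. Since $\Gm$ has finite stabilizers, the residue extension of $q'$ over $q$ is transcendental. Each component of $Z'$ or $W'$ has transcendence degree $1$ over a component of $Z$ or $W$. The dimension inequality gives $\dim\cO_{Z',q'}\le\dim\cO_{Z,q}$, and likewise for $W'$.
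\end{proof}

At invariant points of $Z$, the number $\dim\cO_{W,q}$ is at most two plus the largest codimension of a component of $Z$. So $d$ stays bounded under blow-ups, and all invariants that we meet lie in one well-ordered set.

\begin{Def}\label{Def:essential}
For an invariant point $\eta\in\Sigma$ of height $1$, let $V_\eta$ be the set of $q\in\overline{\{\eta\}}$ such that
\begin{itemize}
\item $H_q(Z)=H_\eta(Z)$ and $\cJ^\eta$ is a center at $q$;
\item after blowing up $\cJ^\eta$ near $q$, one has $H(Z')<H_\eta(Z)$ at all points over $q$.
\end{itemize}
An invariant point of $\Sigma$ is \emph{essential} if it has height $1$ or lies in no $V_\eta$.
\end{Def}

By (H3) and properness, $V_\eta$ is open in $\overline{\{\eta\}}$. It is $T$-stable, and it contains $\eta$ by Proposition~\ref{Prop:drop1}. Again by (H3) and properness,
\begin{equation}\label{eq:stratum}
\{H\ge H_\eta(Z)\}=\overline{\{\eta\}}\quad\text{in a neighborhood of }V_\eta .
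\end{equation}

\begin{Lem}\label{Lem:essential}\
\begin{enumerate}
\item There are finitely many essential points $q$, and their centers $J_q$ are punctual.
\item If $q\ne\eta$ are essential and $q\in\overline{\{\eta\}}$, then $\inv(q)>\inv(\eta)$.
\item Let $\pi\colon W_1\to W$ be regular and equivariant for a surjection $T_1\to T$, where $Z_1=\pi^{-1}Z\subset W_1$ also satisfies our assumptions. The essential points of $Z_1$ are the generic points of the fibers over essential points of $Z$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) An essential point is a generic point of $\Sigma$ or of one of the finitely many closed sets $\overline{\{\eta\}}\smallsetminus V_\eta$. Suppose that $q\in\Sigma$ is invariant and $J_q$ is not punctual. Then $q$ has height $2$, and the generic point $\eta$ of the support has height $1$. By Lemma~\ref{Lem:support}, $\eta$ is a generic point of $\{H\ge H_q(Z)\}$. So it is invariant, and it lies in $\Sigma$ by (H3). By the same lemma, $J_q$ is the stalk of $\cJ^\eta$. Proposition~\ref{Prop:drop1} gives $q\in V_\eta$, so $q$ is not essential.

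(2) The point $\eta$ has height $1$. We show, for all data and every invariant $q\ne\eta$ in $\overline{\{\eta\}}$, that $\inv(q)\ge\inv(\eta)$, with strict inequality if $J_q$ is punctual. We use induction on $\inv(q)$, and may assume $H_q(Z)=H_\eta(Z)$. If $J_q$ is not punctual, Lemma~\ref{Lem:support} shows that $\eta$ is the generic point of its support and that $\inv(q)=\inv(\eta)$. If $J_q$ is punctual, blow up $\cJ^q$, and let $\eta'$ be the invariant point over $\eta$. By properness, its closure contains an invariant point $q'$ over $q$. Theorem~\ref{Thm:local} and induction give $\inv(q)>\inv(q')\ge\inv(\eta')=\inv(\eta)$.

(3) Let $q_1\in\pi^{-1}\Sigma$ be invariant, with image $q$. Suppose $q\in V_\eta$. Then $\pi^{-1}\overline{\{\eta\}}$ is regular at $q_1$; let $\eta_1$ be the generic point of its component through $q_1$. By \eqref{eq:pullback} and (H1), $q_1\in V_{\eta_1}$. Conversely, let $q_1\in V_{\eta_1}$ and $\eta=\pi(\eta_1)$. Then $\eta$ has height $1$. By \eqref{eq:pullback} and \eqref{eq:stratum}, $\cJ^\eta$ pulls back to $\cJ^{\eta_1}$ near $q_1$. So $q\in V_\eta$, by Lemma~\ref{Lem:coord}(2) and (H1).

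If $q_1$ is generic in its fiber, it has the same height as $q$, so one is essential exactly when the other is. If not, then $q$ has height $1$ and $q_1$ has height $2$. Since $q\in V_q$, the point $q_1$ is not essential.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:main} and~\ref{Thm:res}]
Let $q_1,\dots,q_m$ be the essential points with invariant $\maxinv(Z)$. Suppose that $q\ne q_i$ is an invariant point in the closure of $q_i$, so that $q_i$ has height $1$. By Lemma~\ref{Lem:essential}(2), $q$ is not essential. Take any $\eta$ with $q\in V_\eta$. Then $H_\eta(Z)=H_q(Z)\ge H_{q_i}(Z)$, and equality holds by maximality. Now \eqref{eq:stratum} forces $\eta=q_i$.

It follows that the closures of the $q_i$ are pairwise disjoint, and that $V_{q_i}=\overline{\{q_i\}}$ when $q_i$ has height $1$. So each $\cJ^{q_i}$ is a center on all of $W$. They have the same positive weights, and $\cJ=\bigcap\cJ^{q_i}$ is a $T$-invariant center. It is unique because a center is determined at the generic points of its support. This proves (1), and (2) is Lemma~\ref{Lem:dim}.

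For (3), let $q'$ be an essential point of $Z'$, with image $q$. If $q=q_i$, then $\inv(q')<\inv(q_i)$ by Theorem~\ref{Thm:local}. If $q$ is another point of the support, it lies in some $V_{q_i}$, and $H_{q'}(Z')<H_{q_i}(Z)$. If $q$ is outside the support, apply Lemma~\ref{Lem:essential}(3) to $W'\smallsetminus E\to W$. It shows that $q$ is essential, and $\inv(q')=\inv(q)<\maxinv(Z)$.

The process stops because the invariants lie in a well-ordered set. Compatibility with regular morphisms follows from Lemma~\ref{Lem:essential}(3), Proposition~\ref{Prop:unique}(3) and \eqref{eq:pullback}. Theorem~\ref{Thm:res} is the case $n=0$, since proper transforms of reduced schemes are reduced.
\end{proof}

\section{Comparison with dimension three}\label{Sec:examples}

We return to the umbrella, and then prove Theorem~\ref{Thm:sharp}. All examples are hypersurfaces. We write centers as $(x_1^{a_1},\dots,x_d^{a_d})$, with $x_i$ of value $1/a_i$ and invariant $(a_1,\dots,a_d)$.

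\begin{Ex}
For $x^2+y^2z$ in characteristic $2$, the generic point $\eta$ of the $z$-axis has center $(x^2,y^2)$. Its blow-up is regular, so $\eta$ is the only essential point and one step suffices.

For the isolated singularity $x^2+y^2z+yz^4$ we must blow up $(x^2,y^3,z^3)$. The proper transform $x'^2+y'^2z'+s^4y'z'^4$ is singular along the orbit $s=x'=y'=0$. At the generic point of this orbit, $z'$ is not a square in the residue field. So the invariant there begins with $(2,2)$, and it has dropped.
\end{Ex}

In the next two examples $p$ is any prime and $b=p^2+p+1$.

\begin{Ex}[Proof of Theorem~\ref{Thm:sharp}(1)]
We exploit the translation symmetry of W{\l}odarczyk's umbrella. Over $\IF_p$, let
\[
f=x^p+y^pz+y^b+z^b+w^b .
\]
The partial derivatives show that the origin is the only singular point. Since $x^p+y^pz=(x+yw)^p+y^p(z-w^p)$, both
\[
(x^p,\,y^{p+1},\,z^{p+1},\,w^b)\qquad\text{and}\qquad\big((x+yw)^p,\,y^{p+1},\,(z-w^p)^{p+1},\,w^b\big)
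\]
are admissible. They differ, because the first gives $z-w^p$ the value $p/b<1/(p+1)$.

Suppose that $(x_1^p,x_2^{a_2},x_3^{a_3},x_4^{a_4})$ is admissible with larger invariant. In the completion, $V(x_1)$ is a graph $x=\varphi(y,z,w)$ with $\ord\varphi\ge2$. The restriction $\bar f$ of $f$ to this graph has initial form $y^pz$. Hence $a_2=a_3=p+1$ and $a_4>b$. Moreover, on the graph $(x_2,x_3)=(y_1,z_1)$, where $y_1=y-\alpha(w)$ and $z_1=z-\beta(w)$, with $\alpha,\beta$ of order at least $2$.

Expand $\bar f$ in $y_1,z_1$ over $\IF_p[[w]]$. For $i+l\le p$, the coefficient of $y_1^iz_1^l$ must have order greater than $b(p+1-i-l)/(p+1)$. The coefficient of $z_1$ is $\alpha^p+\beta^{b-1}$, so $\ord\alpha>b/(p+1)$. The coefficient of $y_1^p$ has the form $\gamma^p+\beta+\binom bp\alpha^{b-p}$, so $\ord(\beta+\gamma^p)>b/(p+1)$. The constant coefficient has the form
\[
\gamma_0^p+\alpha^p\beta+\alpha^b+\beta^b+w^b\equiv(\gamma_0-\alpha\gamma)^p+w^b\pmod{w^{b+1}}.
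\]
As $p\nmid b$, its order is at most $b$. This is a contradiction, so both centers have maximal invariant.
\end{Ex}

\begin{Ex}[Proof of Theorem~\ref{Thm:sharp}(2)]
On $\Spec\IF_p[\lambda^{\pm1},x,y,z,w]$, let
\[
f=x^p+\lambda y^p+zu^{p+1}+x^b+(\lambda w^p)^{pb},\qquad u=z^p+\lambda w^p .
\]
Let $\Gm$ act on $(\lambda,x,y,z,w)$ with weights $(p,0,-1,0,-1)$. It fixes $f$ and has finite stabilizers. The vanishing of $\partial_xf$, $\partial_zf$, $\partial_\lambda f$ and $f$ gives in turn $x=0$, $u=0$, $y=0$ and $w=0$. So the singular locus is the single orbit $x=y=z=w=0$. We localize at its generic point, which has residue field $K=\IF_p(\lambda)$.

The center $J=(x^p,y^p,z^b,w^b)$ is admissible. Consider any admissible center with invariant at least $(p,p,b,b)$. Since $X^p+\lambda Y^p$ is not a multiple of a power of a linear form over $K$, we have $a_1=a_2=p$. Formally, $V(x_1,x_2)$ is a graph $x=\varphi(z,w)$, $y=\psi(z,w)$, with $\varphi,\psi$ of order at least $2$. On this graph $f$ has order at least $b$. The order of $\varphi^p+\lambda\psi^p$ is $p\min(\ord\varphi,\ord\psi)$, so it exceeds $b$. Thus the initial form on the graph is $zu^{p+1}$, which forces $a_3=a_4=b$. Also $x$ and $y$ have value at least $1/p$. By Lemma~\ref{Lem:coord} the center is $J$. So $J$ is the unique center of maximal invariant.

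Its blow-up is given by $(x,y,z,w)=(s^bx',s^by',s^pz',s^pw')$. Put $u'=z'^p+\lambda w'^p$, and let $q'$ be the invariant point $(s,x',y',u')$ of $B_+$. There $w'$ is a unit. With $x_1=x'-y'z'/w'$, the elements $x_1,y',u',s$ form a regular system of parameters, and
\[
f'\equiv x_1^p+u'(y'/w')^p+z'u'^{p+1}\pmod{s^{p+1}} .
\]
So the invariant at $q'$ is at least $(p,p+1,p+1,p+1)$, which is greater than $(p,p,b,b)$.

The cause is the classical growth of the directrix under an inseparable residue extension. For surfaces this is ruled out in the first step of the proof of Lemma~\ref{Lem:near}.
\end{Ex}

\end{document}
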